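\documentclass[final,1p,times,authoryear]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\dd}{\partial}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\begin{frontmatter}

\title{The complexity of deciding the consistency of differential equations}
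\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Differential elimination decides whether a system of algebraic partial differential equations has a solution, but the published upper bounds for this problem grow like the Ackermann function, while the lower bound comes from polynomial ideal membership. We show that the problem has doubly exponential complexity: it is hard for nondeterministic doubly exponential time, and it can be solved in doubly exponential space. This holds for complex and for real solutions. The lower bound follows from a simulation theorem: every polynomial system that a Turing machine writes in doubly exponential time can be encoded in a differential system of polynomial size. One may take this system to have a single unknown and, apart from one quadratic equation, to be linear with constant coefficients. Applications include an unconditional doubly exponential lower bound for the running time of every differential elimination algorithm, and a polynomial space consistency test for each fixed number of derivations.
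\end{abstract}

\end{frontmatter}

\tableofcontents

\section{Introduction}

This paper concerns the cost of deciding whether a finite system of algebraic partial differential equations is consistent. A short differential system can carry a large algebraic one. For example, if $f$ is a polynomial in $x$ of degree $2N-2$, then
\begin{equation}\label{example}
\begin{cases}\dd_x^Nu=0\\ u^2=f\end{cases}
\end{equation}
says that the $N$ coefficients of a polynomial $u$ satisfy $2N-1$ quadratic equations. The equations in this example are very special. We ask which algebraic systems can be hidden in a differential system, how large they can be, and whether anything substantially harder can be hidden there.

To be precise, a \emph{system} is a finite list of differential polynomial equations in $n$ unknowns, with coefficients in $\Z[x_1,\dots,x_m]$ and derivations $\dd_i=\dd/\dd x_i$. Its \emph{size} $s\geq m+n$ is the length of its description, with coefficients in binary and with exponents and orders in unary. It is \emph{consistent over $\CC$} if it has a solution in a differential field extension of $\Q(x_1,\dots,x_m)$, and \emph{consistent over $\RR$} if that extension can be chosen formally real. These conditions amount to the existence of a holomorphic, respectively real analytic, solution on some open set; see Section~\ref{smooth}. The classes $\mathsf{2NEXPTIME}$ and $\mathsf{2EXPSPACE}$ consist of the problems solvable in nondeterministic time, respectively space, $2^{2^{s^{O(1)}}}$. All reductions are many-one.

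\begin{theorem}\label{main}
Let $\KK$ be $\CC$ or $\RR$. Consistency over $\KK$ is $\mathsf{2NEXPTIME}$-hard and belongs to $\mathsf{2EXPSPACE}$. More precisely:
\begin{enumerate}
\item Every problem that reduces in doubly exponential time to the solvability of polynomial equations over $\KK$ reduces in polynomial time to consistency over $\KK$. This remains true for systems in one unknown $u$ that consist of linear equations with constant coefficients and the single equation $\dd_1u=(\dd_2u)^2$.
\item Consistency over $\KK$ can be decided in space $s^{O(m^{m+1})}$.
\end{enumerate}
\end{theorem}

Consistency was shown to be decidable by \citet{Seidenberg}, who also raised the question of effective bounds. For one derivation, elementary bounds are due to \citet{Grigoriev}; see also \citep{OPV}. For several derivations, the first explicit bound in the differential Nullstellensatz appeared in \citep{GKOS}. It was improved in \citep{GKO} by means of a theorem of \citet{Pierce} on prolongations of differential kernels, and \citet{GLS} then greatly reduced the number of prolongations required. Orders in the Rosenfeld--Gr\"obner algorithm were bounded in \citep{GOP}. All of these bounds for several derivations are of Ackermann type in $m$.

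In the other direction, $f\in\Q[\dd_1,\dots,\dd_m]$ lies outside the ideal $(f_1,\dots,f_l)$ exactly when the equations $f_iu=0$ and $v\cdot fu=1$ are consistent; compare \citep[\S4]{GKO}. Consistency is therefore $\mathsf{EXPSPACE}$-hard by the theorem of \citet{MM}. This is the best earlier lower bound that we know, and the unconditional bound on running time that it gives is singly exponential. Theorem~\ref{main} raises it by a full exponential, and shows that no further exponential is possible for space.

We do not prove completeness for a complexity class. The two bounds in Theorem~\ref{main} are the doubly exponential counterparts of the classical bounds for polynomial equations, whose solvability is $\mathsf{NP}$-hard and in $\mathsf{PSPACE}$ \citep{Canny}. The exact complexity of that problem is also open, although finer upper bounds are known \citep{Koiran,AGS}.

The lower bound is proved in Section~\ref{simulation}. A version of the Mayr--Meyer construction expresses $\dd_x^Nu=0$, for $N=2^{2^k}$, by a system of size polynomial in $k$. Once this is available, substitutions and coefficientwise products of polynomials can be expressed as well. These operations suffice to run a Turing machine and then impose the equations that it has written.

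The upper bound has two steps. In Section~\ref{realizations} we show that a differential kernel of doubly exponential length already guarantees a solution. In Section~\ref{algorithm} we decide the existence of a kernel in space polynomial in the number of its generators.

Section~\ref{applications} contains the following applications.
\begin{enumerate}
\item Every algorithm for differential elimination, or for radical differential ideal membership, needs doubly exponential time in the worst case.
\item For each fixed number of derivations, consistency is in $\mathsf{PSPACE}$. If exponents and orders are written in binary, it is $\mathsf{NEXPTIME}$-hard already for four derivations.
\item The existence of a smooth local solution of one real equation of degree four in one unknown is $\mathsf{2NEXPTIME}$-hard and in $\mathsf{2EXPSPACE}$.
\end{enumerate}

\section{Differential kernels and preliminaries}\label{prelim}

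All fields have characteristic zero. We start with some normal forms.

\begin{lemma}\label{normal}
Each of the following can be computed from a system $\Sigma$ in polynomial time.
\begin{enumerate}
\item A system with the same derivations, of order at most one and degree at most two, with integer coefficients, that is consistent over $\CC$ (over $\RR$) exactly when $\Sigma$ is.
\item A system with the same derivations that is consistent over $\RR$ exactly when $\Sigma$ is consistent over $\CC$.
\item A system of the form described in Theorem~\ref{main}(1) that is consistent over $\CC$ (over $\RR$) exactly when $\Sigma$ is.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Replace each $x_i$ by an unknown $X_i$ with $\dd_iX_i=1$ and $\dd_jX_i=0$ for $j\neq i$. Then introduce unknowns for the intermediate derivatives and products. We can arrange that every nonlinear term is a product $u_iu_j$ of undifferentiated unknowns.

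(2) Apply (1), substitute $v_j+\sqrt{-1}\,w_j$ for $u_j$, and separate real and imaginary parts. A solution of the new system in a field $F$ gives a solution of the old one in $F(\sqrt{-1})$. Conversely, a consistent system has a holomorphic solution near some point, by Ritt's theorem of zeros \citep{Ritt,PPR}. Since the coefficients are constant, we may move this point to the origin. The new system then has a solution in $\RR[[x_1,\dots,x_m]]$, whose fraction field is formally real.

(3) Apply (1). Add independent variables $y_1,\dots,y_n$, unknowns $v,w$, and the equations
$$
\dd_{y_j}u_i=0,\qquad \dd_{y_i}v=u_i,\qquad w=v^2.
$$
These are solved by $v=\sum y_iu_i$, and they imply $2u_iu_j=\dd_{y_i}\dd_{y_j}w$. Hence all the other equations can be made linear. Now list the unknowns as $v_1=w$, $v_2=v$, $v_3,\dots$, add independent variables $t_1,t_2,\dots$, and replace $v_i$ by $\dd_{t_i}u$. A solution $(v_i)$ gives the solution $u=\sum t_iv_i$, and a solution $u$ gives the solution $(\dd_{t_i}u)$. Adjoining the new variables preserves formal reality.
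\end{proof}

For $b\geq0$, let $z_b$ be the tuple of indeterminates consisting of $x_1,\dots,x_m$ and the $u_l^\alpha$ with $1\leq l\leq n$, $\alpha\in\N^m$ and $|\alpha|\leq b$. Its length is
$$
\nu(b)=m+n\binom{m+b}{m}.
$$
We omit the subscript $l$, and we write ${\bf i}$ for the $i$-th unit vector of $\N^m$. The total derivative $D_i:\Q[z_{b-1}]\to\Q[z_b]$ is the derivation that extends $\dd/\dd x_i$ and sends $u^\alpha$ to $u^{\alpha+{\bf i}}$.

\begin{definition}\label{kernel}
A \emph{differential kernel} of length $b\geq1$ is a prime ideal $\fp$ of $\Q[z_b]$ such that $D_i(\fp\cap\Q[z_{b-1}])\subseteq\fp$ for all $i$. It is \emph{real} if the fraction field of $\Q[z_b]/\fp$ is formally real. A \emph{regular realization} of $\fp$ is an $n$-tuple in a differential field extension of $\Q(x)$ whose ideal of relations of order at most $b$ is $\fp$.
\end{definition}

The condition on $\fp$ forces $\fp\cap\Q[x]=0$. The fraction field of $\Q[z_b]/\fp$ is thus a differential kernel over $\Q(x)$ in the sense of \citep{GLS}.

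If $F$ is a field with a finite set $\Delta$ of commuting derivations, the ring $F[\Delta]$ of linear differential operators is a left and right Noetherian domain. Consequently the torsion elements of an $F[\Delta]$-module form a submodule, and every finitely generated torsion-free module embeds in a free module \citep[Chapter 7]{GW}. Applying this to the finitely generated submodules of a module, we obtain:

\begin{fact}\label{basechange}
If $E$ is a torsion-free $F[\Delta]$-module and $F'$ is a $\Delta$-field extension of $F$, then $F'\otimes_FE$ is a torsion-free $F'[\Delta]$-module.
\end{fact}

\begin{lemma}\label{sym}
If $E$ is a torsion-free $F[\Delta]$-module, then every nonzero homogeneous element $g$ of positive degree in $\Sym_FE$ is $\Delta$-transcendental over $F$.
\end{lemma}
\begin{proof}
Let $F'$ be the fraction field of $\Sym_FE$. Suppose $G(g)=0$, where $G$ is a nonzero $\Delta$-polynomial over $F$ of least total degree. Taking differentials gives $L\,dg=0$ in $\Omega_{F'/F}=F'\otimes_FE$. The coefficients of $L\in F'[\Delta]$ are the partial derivatives of $G$ at $g$, so $L\neq0$ by minimality. Since $dg\neq0$, this contradicts Fact~\ref{basechange}.
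\end{proof}

We use the basic properties of semialgebraic sets over real closed fields as presented in \citep{BCR}, and the following bounds of \citet[Theorems 1.1 and 1.2]{Renegar}. The passage from parallel time to space is the standard one \citep{Borodin}.

\begin{fact}\label{renegar}
Consider a prenex formula over the reals with a bounded number of quantifier blocks and at most $\sigma$ variables. Suppose that its quantifier-free part is a Boolean formula of size at most $\sigma$ in sign conditions on integer polynomials, whose degrees and coefficient bit lengths are at most $2^\sigma$.
\begin{enumerate}
\item The formula is equivalent to a quantifier-free one whose polynomials have degree $2^{\sigma^{O(1)}}$.
\item If it is a sentence, it can be decided in parallel time $\sigma^{O(1)}$ with $2^{\sigma^{O(1)}}$ processors, and hence in work space $\sigma^{O(1)}$.
\end{enumerate}
\end{fact}

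\section{On the simulation of polynomial systems}\label{simulation}

In this section we prove the simulation theorem and deduce Theorem~\ref{main}(1).

\begin{theorem}\label{simulate}
Fix a Turing machine that reads a word $w$ and writes a system $\mathcal E(w)$ of polynomial equations with integer coefficients. Given $w$ and an integer $k\geq1$ such that the machine halts on $w$ within $2^{2^k}$ steps, one can compute, in time polynomial in $|w|+k$, a differential system $\Sigma$ with $O(k)$ derivations and the following properties.
\begin{enumerate}
\item If $\mathcal E(w)$ has a solution in a field $K$, then $\Sigma$ has a solution in polynomials over $K$.
\item If $\Sigma$ has a solution in a differential field, then $\mathcal E(w)$ has a solution in the constants of that field.
\end{enumerate}
\end{theorem}

\subsection{Powers of an operator}

The first step is the counting device of \citet{MM}. We give it in a form that applies to any operator and places no restriction on its argument. For a finite set $Y$ of variables, let $\mathcal W(Y)$ be the Weyl algebra over $\Q$ generated by the $v$ and $\dd_v$ with $v\in Y$.

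\begin{lemma}\label{power}
In time polynomial in $k$ one can compute a set $Y_k$ of $3k+1$ variables and a homogeneous linear system $G_k$ over $\mathcal W(Y_k)$, with four distinguished unknowns $f,g,a,b$, such that the following hold for every $\mathcal W(Y_k)$-module $E$ and every endomorphism $X$ of this module.
\begin{enumerate}
\item Every solution of $G_k$ in $E$ with $b=Xa$ satisfies $g=X^{2^{2^k}}f$.
\item Every $f\in E$ killed by all $\dd_v$ with $v\in Y_k$ occurs in such a solution.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y_0=\{t\}$, and let $G_0$ be
$$
\dd_tf=\dd_th=\dd_tg=0,\qquad a=f+th,\qquad b=h+tg.
$$
Here $b=Xa$ is equivalent to $h=Xf$ and $g=Xh$.

Suppose that $G_k$ has been constructed, and put $N=2^{2^k}$. Let $Y_{k+1}$ consist of $Y_k$ and three new variables $p,q,t$. Take a copy of $G_k$ with distinguished unknowns ${\bf f},{\bf g},{\bf a},{\bf b}$, and require all of its unknowns to be killed by $\dd_t^3$. Add unknowns $f,g,a,b,h,a_1,a_2$, required to be killed by $\dd_t$, and the equations
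\begin{align*}
{\bf f}&=\dd_qh+th+t^2h, & {\bf a}&=a+ta_1+t^2a_2,\\
{\bf g}&=\dd_ph+tf+t^2g, & {\bf b}&=b+t\,\dd_qa_1+t^2\dd_pa_2.
\end{align*}
This is $G_{k+1}$. It has $O(k)$ unknowns and $O(k^2)$ equations, each with boundedly many terms.

Let $E_0$ be the kernel of $\dd_t$ in $E$. The kernel of $\dd_t^3$ is the $\mathcal W(Y_k)$-module $E'=E_0\oplus tE_0\oplus t^2E_0$. Let $Z$ be the endomorphism of $E'$ that acts on the three summands as $X$, $\dd_q$ and $\dd_p$, respectively. Then $b=Xa$ is equivalent to ${\bf b}=Z{\bf a}$. By induction this implies ${\bf g}=Z^N{\bf f}$, that is,
\begin{equation}\label{three}
\dd_ph=X^N\dd_qh,\qquad f=\dd_q^Nh,\qquad g=\dd_p^Nh.
\end{equation}
Hence $g=X^{N^2}\dd_q^Nh=X^{N^2}f$, which proves (1).

Given $f$ as in (2), put
$$
h=\frac1{N!}(q+pX^N)^Nf,\qquad g=\dd_p^Nh.
$$
Then \eqref{three} holds, so the elements ${\bf f},{\bf g}\in E'$ defined by the equations above satisfy ${\bf g}=Z^N{\bf f}$. The element ${\bf f}$ is killed by the $\dd_v$ with $v\in Y_k$. By induction, ${\bf f}$ and ${\bf g}$ occur in a solution of $G_k$ in $E'$ with ${\bf b}=Z{\bf a}$. Take $a,a_1,a_2$ to be the components of ${\bf a}$, and $b=Xa$.
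\end{proof}

\subsection{Operations on polynomials}\label{operations}

We now use four \emph{main variables} $x,y,\bar x,\bar y$, together with the auxiliary variables of Lemma~\ref{power}. Let $X$ be multiplication by a main variable, or differentiation with respect to one. If $f$ does not depend on the auxiliary variables, then a copy of $G_k$ and the equation $b=Xa$ express exactly the relation $g=X^{2^{2^k}}f$. This is so both in differential fields and in polynomial rings.

Fix $N=2^{2^\ell}$. Every unknown introduced below will be required to be killed by the auxiliary derivations and by $\dd_x^N,\dd_y^N,\dd_{\bar x}^N,\dd_{\bar y}^N$. In a differential field with constants $K$, this says that it is a polynomial in $K[x,y,\bar x,\bar y]$ of degree less than $N$ in each variable. On such polynomials we can express the following operations with boundedly many unknowns and equations, provided that $N$ exceeds the degrees of the witnesses.

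\smallskip
\noindent\emph{Substitution.} Let $v$ be a main variable, and let $P$ be a polynomial that does not involve $v$. Then $B=A|_{v=P}$ if and only if, for some polynomial $H$,
$$
\dd_vB=0\qquad\text{and}\qquad A-B=(v-P)H.
$$

\smallskip
\noindent\emph{Hadamard product.} For $A=\sum a_{ij}x^iy^j$ and $B=\sum b_{ij}x^iy^j$, let $A\odot B=\sum a_{ij}b_{ij}x^iy^j$. Put $\vartheta_1=x\dd_x-\bar x\dd_{\bar x}$ and $\vartheta_2=y\dd_y-\bar y\dd_{\bar y}$. Then $C=A\odot B$ if and only if, for some polynomials $H_0,H_1,H_2$,
$$
A(x,y)B(\bar x,\bar y)=H_0+\vartheta_1H_1+\vartheta_2H_2,\qquad
\vartheta_1H_0=\vartheta_2H_0=0,\qquad C=H_0|_{\bar x=\bar y=1}.
$$
Indeed, $\vartheta_1$ and $\vartheta_2$ are diagonal in the monomial basis. The first two conditions can therefore be met, and they force $H_0=\sum a_{ij}b_{ij}(x\bar x)^i(y\bar y)^j$.

\smallskip
\noindent\emph{Coefficientwise maps.} Let $\rho$ be a fixed polynomial over $\Q$ without constant term. Write $\rho[A_1,\dots,A_e]$ for the result of applying $\rho$ coefficientwise to $A_1,\dots,A_e\in K[x,y]$. This is a linear combination of Hadamard products.

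\smallskip
Storing a hard problem in the coefficients of a solution is an idea familiar from the undecidability results for power series solutions of \citet{DL}. Here the bound on the degrees is what makes the coefficients meaningful in an arbitrary differential field.

\subsection{Running a machine and solving its output}

\begin{proof}[Proof of Theorem~\ref{simulate}]
By introducing unknowns for intermediate results and using $2uv=(u+v)^2-u^2-v^2$, any polynomial system can be brought in polynomial time to the form
\begin{equation}\label{quadratic}
\sum_{j<h}\left(a_{ij}\zeta_j^2+b_{ij}\zeta_j+c_{ij}\right)=0\quad(0\leq i<h),
\qquad a_{ij},b_{ij},c_{ij}\in\{0,1,-1\}.
\end{equation}
After increasing $k$ by a constant and padding with zeros, we may take $h=2^{2^k}$.

There is then a fixed deterministic one-tape machine with the following behaviour. Its cells are numbered $0,1,2,\dots$, and it never visits cell $0$, which is blank. Started on $w$ and the unary expansion of $k$, it halts after $h^{O(1)}$ steps, with the triple $(a_{ij},b_{ij},c_{ij})$ in cell $1+hi+j$ and all other cells blank. Choose $M=2^{2^{k+O(1)}}$ greater than its running time, the length of its input, and $h^2$. We use Section~\ref{operations} with $N=M^4$.

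Encode the content of a cell, together with the state when the head is there, by an integer in a fixed finite set. Let $0$ stand for a blank cell without the head. Let $s_{ij}$ be the code of cell $j$ at time $i$, where a halted configuration stays unchanged and $s_{i,-1}=0$. By interpolation there is a fixed polynomial $\rho$ over $\Q$, without constant term, such that
$$
s_{i+1,j}=\rho(s_{i,j-1},s_{ij},s_{i,j+1}).
$$
The polynomial $S_0=\sum_js_{0j}y^j$ can be written down in polynomial time. For unknowns $S,S',R\in K[x,y]$, impose
\begin{equation}\label{run}
\dd_x^MS=0,\qquad S=yS',\qquad \dd_xR=0,\qquad S+x^MR=S_0+x\,\rho[yS,S,S'].
\end{equation}
Comparing the coefficients of $x^0,x^1,\dots,x^M$ in turn shows that \eqref{run} has exactly one solution, for which
$$
S=\sum_{i<M}\sum_js_{ij}x^iy^j,\qquad R=\sum_js_{Mj}y^j.
$$

Let $\alpha$ be a fixed polynomial with $\alpha(0)=0$ that sends the code of a cell holding a triple to the first entry of the triple, and all other codes to $0$. The conditions
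$$
A\in K[x,y],\qquad \dd_y^hA=0,\qquad y\cdot A|_{x=y^h}=\alpha[R]
$$
have the unique solution $A=\sum a_{ij}x^iy^j$. In the same way we obtain $B=\sum b_{ij}x^iy^j$ and $C=\sum c_{ij}x^iy^j$.

Finally, for unknowns $Z_0\in K[y]$ and $Z\in K[x,y]$, impose
\begin{equation}\label{solve}
(x-1)Z=(x^h-1)Z_0,\qquad \left(A\odot Z\odot Z+B\odot Z+C\right)\big|_{y=1}=0.
\end{equation}
If $Z_0=\sum\zeta_jy^j$, the first equation says that $Z=\sum_{i<h}\sum_j\zeta_jx^iy^j$. The coefficient of $x^i$ in the second is then the $i$-th equation of \eqref{quadratic}.

Let $\Sigma$ be the resulting system. It consists of boundedly many systems $G_{k+O(1)}$, of $O(k)$ short equations, and of the equation containing $S_0$. It therefore has $O(k)$ derivations and can be computed in polynomial time. We have just verified (2). For (1), take $Z_0=\sum_{j<h}\zeta_jy^j$ for a solution $\zeta$ of \eqref{quadratic}. All the polynomials above, and the witnesses for their substitutions and Hadamard products, then have degree $O(M)$ in each variable. This is less than $N$ if the constant in the choice of $M$ is large enough. Lemma~\ref{power}(2) supplies polynomial values for the remaining unknowns.
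\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Apply Theorem~\ref{simulate} to a machine that computes the given reduction, with $k$ a suitable polynomial in $|w|$. If $\mathcal E(w)$ has a solution in some field, it has one in $\CC$ by Hilbert's Nullstellensatz. If it has a solution in a formally real field, it has one in $\RR$ by the Artin--Lang theorem. Thus $\Sigma$ is consistent over $\KK$ if and only if $\mathcal E(w)$ is solvable in $\KK$. Lemma~\ref{normal}(3) puts $\Sigma$ in the stated form.

By Cook's theorem, every problem in $\mathsf{2NEXPTIME}$ reduces in doubly exponential time to Boolean satisfiability, and hence to the solvability of polynomial equations over $\KK$. Consistency is therefore $\mathsf{2NEXPTIME}$-hard.
\end{proof}

\section{On the existence of regular realizations}\label{realizations}

For the upper bound we need an elementary substitute for the prolongation bound of \citep{GLS}, and it has to preserve reality. We have not tried to optimize the exponent.

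\begin{theorem}\label{realize}
Let $r\geq1$ and $T\geq(5n(r+1))^{m^m}$. If $\fp$ is a differential kernel of length $T$, then $\fp\cap\Q[z_r]$ has a regular realization. If $\fp$ is real, the realization can be found in a formally real field.
\end{theorem}

As in the Cartan--K\"ahler theorem, we build a solution along a generic curve, then along a generic surface, and so on. Each step uses a free extension of the kind constructed by \citet{Lando}.

Let $\Delta_k=\{\delta_1,\dots,\delta_k\}$ be a set of auxiliary commuting derivations, and let $P^k_b$ be the ring of $\Delta_k$-polynomials over $\Q$ in the indeterminates $z_b$. Note that the $x_i$ are among these indeterminates. For a tuple $\phi=(\phi_1,\dots,\phi_m)$ of further $\Delta_k$-indeterminates, let $\nabla_\phi:P^k_{b-1}\to P^k_b\{\phi\}$ be the derivation that commutes with $\Delta_k$ and satisfies
$$
\nabla_\phi x_i=\phi_i,\qquad \nabla_\phi u^\alpha=\sum_iu^{\alpha+{\bf i}}\phi_i.
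$$
Its values are linear forms in the derivatives of the $\phi_i$. The \emph{contact equations} for a derivation $\delta$ are
\begin{equation}\label{contact}
\delta u^\alpha=\sum_iu^{\alpha+{\bf i}}\,\delta x_i.
\end{equation}

\begin{definition}\label{kkernel}
A \emph{$k$-kernel} of length $b$ is a prime $\Delta_k$-ideal $\fp$ of $P^k_b$ such that
\begin{enumerate}
\item[(a)] $x_1,\dots,x_m$ are $\Delta_k$-algebraically independent modulo $\fp$;
\item[(b)] the contact equations for $\delta_1,\dots,\delta_k$ with $|\alpha|<b$ hold modulo $\fp$;
\item[(c)] for every $f\in\fp\cap P^k_{b-1}$, all coefficients of $\nabla_\phi f$ lie in $\fp$.
\end{enumerate}
It is \emph{real} if the fraction field of $P^k_b/\fp$ is formally real.
\end{definition}

A $0$-kernel is the same as a differential kernel. The inductive step is the following.

\begin{proposition}\label{step}
Let $b\geq1$, and let $\fp$ be a $k$-kernel of length $B\geq b+2\nu(b)+2$. There is a $(k+1)$-kernel $\fq$ of length $b$ with $\fq\cap P^k_b=\fp\cap P^k_b$. If $\fp$ is real, so is $\fq$.
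\end{proposition}

Fix such a $\fp$, and write $\Delta=\Delta_k$ and $\delta=\delta_{k+1}$. For $j\leq B$, let $F_j$ be the fraction field of $P^k_j/(\fp\cap P^k_j)$. By (c), for $j<B$ the map $\nabla_\phi$ induces a derivation
$$
\nabla_\phi:F_j\longrightarrow\bigoplus_iF_{j+1}[\Delta]\phi_i
$$
that commutes with $\Delta$.

\subsection{A free extension}

Let $j\leq B-2$ and $F=F_{j+1}$. The module of differentials $\Omega=\Omega_{F/\Q}$ is an $F[\Delta]$-module, with $\Delta$ commuting with $d$. Let $\Omega'$ be the set of $\omega\in\Omega$ such that $L\omega\in F\,dF_j$ for some nonzero $L\in F[\Delta]$. Then $\Omega'$ is a submodule and $\Omega/\Omega'$ is torsion-free. The derivation $\nabla_\phi$ on $F$ corresponds to an $F[\Delta]$-linear map
$$
\iota:\Omega\longrightarrow\bigoplus_iF_{j+2}[\Delta]\phi_i.
$$
The next lemma is the reason for using indeterminates $\phi_i$ rather than a fixed direction.

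\begin{lemma}\label{values}
We have $\iota(\Omega')\subseteq\bigoplus_iF[\Delta]\phi_i$.
\end{lemma}
\begin{proof}
Let $L\omega\in F\,dF_j$ with $L\neq0$, and write $\iota(\omega)=\sum Q_i\phi_i$. Then $LQ_i\in F[\Delta]$ for each $i$. Leading coefficients with respect to a monomial order multiply, so the leading coefficient of $Q_i$ lies in $F$. Subtract the leading term from $Q_i$ and repeat.
\end{proof}

Choose $\mathcal T\subset F$ such that the $dt$ with $t\in\mathcal T$ form an $F$-basis of $\Omega/\Omega'$. Let $R_j$ be the polynomial ring over $F$ in the variables
$$
t^{(e)}\quad\text{and}\quad\theta\delta^{e-1}\phi_i
\qquad(t\in\mathcal T,\ e\geq1,\ 1\leq i\leq m,\ \theta\text{ a monomial in }\Delta).
$$
We call $e$ the \emph{level} of these variables. Let $\lambda:\Omega\to R_j$ be the $F$-linear map that agrees with $\iota$ on $\Omega'$ and sends $dt$ to $t^{(1)}$. Define a derivation $\delta$ of $R_j$ by $\delta f=\lambda(df)$ for $f\in F$, and by raising the level of each variable by one. Extend each $\delta_l\in\Delta$ to $R_j$ by its natural action on the derivatives of the $\phi_i$ and by $\delta_lt^{(e)}=\delta^e\delta_lt$.

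These derivations commute. Indeed, $[\delta_l,\delta]$ kills the variables and the elements of $\mathcal T$ by construction. Its restriction to $F$ corresponds to the $F$-linear map $\delta_l\lambda-\lambda\delta_l$ on $\Omega$. This map vanishes on the $dt$, and it vanishes on $\Omega'$ because $\iota$ is $F[\Delta]$-linear. So $[\delta_l,\delta]=0$. Since $\delta x_i=\phi_i$, the field $F$ generates $R_j$ as a $\delta$-ring. The derivation $[\delta_l,\delta_{l'}]$ kills $F$ and commutes with $\delta$, so it is zero as well.

Thus $R_j$ is a $\Delta_{k+1}$-domain that contains $F_{j+1}$. In it the $x_i$ are $\Delta_{k+1}$-algebraically independent, and the contact equations for $\delta$ hold for $|\alpha|\leq j$.

\begin{lemma}\label{universal}
Let $S$ be a $\Delta_{k+1}$-ring, and let $\sigma:F_{j+2}\to S$ be a $\Delta$-homomorphism. Suppose that $\sigma(z_{j+2})$ satisfies the contact equations for $\delta$ with $|\alpha|\leq j+1$. Then the restriction of $\sigma$ to $F_{j+1}$ extends to a $\Delta_{k+1}$-homomorphism $R_j\to S$.
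\end{lemma}
\begin{proof}
Extend $\sigma$ to a $\Delta$-homomorphism on $F_{j+2}\{\phi\}$ by $\sigma\phi_i=\delta\sigma x_i$. The derivations $\delta\sigma$ and $\sigma\nabla_\phi$ from $F$ to $S$ commute with $\Delta$ and agree on $z_{j+1}$, so they are equal. Define a ring homomorphism $\tilde\sigma:R_j\to S$ extending $\sigma|_F$ by
$$
t^{(e)}\mapsto\delta^e\sigma t,\qquad \theta\delta^{e-1}\phi_i\mapsto\theta\delta^e\sigma x_i.
$$
The maps $\tilde\sigma\lambda$ and $\sigma\iota$ agree on $\Omega'$ and on the $dt$. Hence $\tilde\sigma\delta=\delta\tilde\sigma$ on $F$, and therefore on $R_j$. Since $F$ generates $R_j$ as a $\delta$-ring, $\tilde\sigma$ also commutes with $\Delta$.
\end{proof}

The essential property of $R_j$ is that a specialization which is not injective on a finitely generated differential subring lowers the differential transcendence degree of that subring.

\begin{lemma}\label{drop}
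Let $\mathfrak P$ be a prime $\Delta_{k+1}$-ideal of $R_j$, and let $g$ be a nonzero element of $\mathfrak P$. If a tuple $y$ from $R_j$ is $\Delta_{k+1}$-algebraically independent over $\Q$ modulo $\mathfrak P$, then $(y,g)$ is $\Delta_{k+1}$-algebraically independent over $\Q$.
\end{lemma}
\begin{proof}
Let $(\mathcal O,\fm)$ be the localization of $R_j$ at $\mathfrak P$, and let $\kappa$ be its residue field. We first show that $\fm/\fm^2$ is a torsion-free $\kappa[\Delta_{k+1}]$-module.

Put $U=\kappa\otimes\Omega_{R_j/\Q}$. For $e\geq0$, let $U_e$ be the subspace spanned by $dF$ and the differentials of the variables of level at most $e$. Each $U_e$ is stable under $\Delta$, and $\delta U_e\subseteq U_{e+1}$. For $e\geq1$, the map $U_e/U_{e-1}\to U_{e+1}/U_e$ induced by $\delta$ is an isomorphism of $\kappa[\Delta]$-modules.

We have $U_1/U_0=\kappa\otimes_FE$, where $E$ is the $F$-span of the variables of level one. The $F[\Delta]$-module $E$ contains the free module $\bigoplus F[\Delta]\phi_i$, and $\lambda$ identifies the quotient with $\Omega/\Omega'$. So $E$ is torsion-free. By Fact~\ref{basechange}, every $U_e/U_{e-1}$ with $e\geq1$ is torsion-free over $\kappa[\Delta]$.

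Now let $\omega\in U_e\setminus U_{e-1}$ with $e\geq1$, and let $L=\sum_{l\leq h}L_l\delta^l$ with $L_l\in\kappa[\Delta]$ and $L_h\neq0$. The class of $L\omega$ in $U_{e+h}/U_{e+h-1}$ is that of $L_h\delta^h\omega$, which is nonzero. Hence all torsion elements of $U$ lie in $U_0$. The map $d:\fm/\fm^2\to U$ is $\kappa[\Delta_{k+1}]$-linear. Its composite with $U\to U/U_0=\kappa\otimes\Omega_{R_j/F}$ is injective, because $\kappa$ is separable over $F$. So $\fm/\fm^2$ is torsion-free.

The ring $\mathcal O$ is the directed union of the localizations of the polynomial subrings in finitely many variables. A regular system of parameters of one of them has independent differentials, so it is part of a regular system of parameters of each larger one. It follows that $\bigcap_e\fm^e=0$ and that the associated graded ring of $\mathcal O$ is $\Sym_\kappa(\fm/\fm^2)$. Let $\bar g$ be the initial form of $g$, of degree $e\geq1$, and let $\bar y$ be the image of $y$ in $\kappa$.

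Suppose that $G(y,g)=0$ for a nonzero differential polynomial $G$ over $\Q$. Let $G_h$ be its nonzero homogeneous part of least degree $h$ in the derivatives of the last argument. All derivatives of $g$ lie in $\fm^e$, so $G_h(\bar y,\bar g)=0$ in $\fm^{he}/\fm^{he+1}$. By the hypothesis on $y$, this is a nontrivial relation for $\bar g$ over $\kappa$, which contradicts Lemma~\ref{sym}.
\end{proof}

\subsection{Raising the dimension}

\begin{proof}[Proof of Proposition~\ref{step}]
For $b\leq j\leq B-2$, let $\fq_j$ be the kernel of the $\Delta_{k+1}$-homomorphism $P^{k+1}_b\to R_j$ that sends $z_b$ to its image in $F_b$. It is prime, it satisfies (a) and (b) of Definition~\ref{kkernel}, and $\fq_j\cap P^k_b=\fp\cap P^k_b$. If $\fp$ is real, the fraction field of $R_j$ is formally real. It remains to choose $j$ so that (c) holds.

Lemma~\ref{universal}, applied to the inclusion $F_{j+2}\subseteq R_{j+1}$, gives a homomorphism $R_j\to R_{j+1}$. Hence $\fq_j\subseteq\fq_{j+1}$. Let $d_j$ be the differential transcendence degree of $P^{k+1}_b/\fq_j$, so that $1\leq d_j\leq\nu(b)$. If $\fq_j\neq\fq_{j+2}$, then $d_j>d_{j+2}$. To see this, apply Lemma~\ref{drop} to the kernel of $R_j\to R_{j+2}$, an element of $\fq_{j+2}\setminus\fq_j$, and a differential transcendence basis modulo $\fq_{j+2}$. The $\nu(b)+1$ numbers $d_b,d_{b+2},\dots,d_{b+2\nu(b)}$ cannot be strictly decreasing. So there is $j\leq B-4$ with $\fq_j=\fq_{j+2}$.

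Let $\psi=(\psi_1,\dots,\psi_m)$ be new $\Delta_{k+1}$-indeterminates, and let $S=R_{j+2}\{\psi\}[\epsilon]$, where $\epsilon$ is a constant with $\epsilon^2=0$. The map
$$
\sigma:F_{j+2}\to S,\qquad \sigma f=f+\epsilon\nabla_\psi f,
$$
is a $\Delta$-homomorphism. For $|\alpha|\leq j+1$, the contact equations in $R_{j+2}$ give
$$
\delta\nabla_\psi u^\alpha
=\sum_{i,l}u^{\alpha+{\bf i}+{\bf l}}\psi_l\,\delta x_i+\sum_iu^{\alpha+{\bf i}}\delta\psi_i
=\sum_i\left((\nabla_\psi u^{\alpha+{\bf i}})\,\delta x_i+u^{\alpha+{\bf i}}\,\delta\nabla_\psi x_i\right).
$$
Thus $\sigma$ satisfies the hypothesis of Lemma~\ref{universal}, and we obtain a $\Delta_{k+1}$-homomorphism $R_j\to S$. The composite $P^{k+1}_{b-1}\to R_j\to S$ sends $f$ to the image of $f+\epsilon\nabla_\psi f$, since it does so on $z_{b-1}$. If $f\in\fq_j\cap P^{k+1}_{b-1}$, this image is zero. The coefficients of $\nabla_\psi f$ therefore lie in $\fq_{j+2}=\fq_j$, and $\fq=\fq_j$ satisfies (c).
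\end{proof}

\begin{proof}[Proof of Theorem~\ref{realize}]
Put $b_m=r$ and $b_k=b_{k+1}+2\nu(b_{k+1})+2$. For $b\geq1$ we have $b+2\nu(b)+3\leq5n(b+1)^m$. Hence
$$
b_0+1\leq(5n)^{1+m+\dots+m^{m-1}}(r+1)^{m^m}\leq T.
$$
Applying Proposition~\ref{step} $m$ times gives an $m$-kernel $\fq$ of length $r$ with $\fq\cap\Q[z_r]=\fp\cap\Q[z_r]$, which is real if $\fp$ is. Let $F$ be the fraction field of $P^m_r/\fq$.

By (a), the matrix $(\delta_lx_i)$ is invertible over $F$. So there are unique $F$-linear combinations $\dd_1,\dots,\dd_m$ of the $\delta_l$ that extend the derivations $\dd/\dd x_i$ of $\Q(x)$. Their commutators are $F$-linear combinations of the $\delta_l$ that kill every $x_i$, and so they vanish. By (b), $\dd_iu^\alpha=u^{\alpha+{\bf i}}$ for $|\alpha|<r$. The image in $F$ of the tuple $(u_1^0,\dots,u_n^0)$ is the required realization.
\end{proof}

\section{An algorithm to detect differential kernels}\label{algorithm}

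We first restate the existence of a real kernel geometrically. Consider the following data: a polynomial $P\in\Z[z]$ in $N$ variables, with zero set $V\subseteq\RR^N$; the orthogonal projection $\pi$ of $\RR^N$ onto a coordinate subspace $H$; and affine maps $\xi_1,\dots,\xi_m:\RR^N\to H$ with integer coefficients. By a \emph{manifold} we mean a nonempty semialgebraic $C^2$ submanifold of $\RR^N$. A manifold $W$ is \emph{invariant} if
$$
\xi_i(z)\in\pi(T_zW)\qquad\text{for all }z\in W\text{ and all }i.
$$
Given a system $\Sigma$ of order at most $T$, we take $z=z_T$, we let $P$ be the sum of the squares of its equations, we let $H$ be the subspace with coordinates $z_{T-1}$, and we put $\xi_i=D_iz_{T-1}$.

\begin{lemma}\label{geometric}
The system $\Sigma$ is contained in a real differential kernel of length $T$ if and only if $V$ contains an invariant manifold.
\end{lemma}
\begin{proof}
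Let $\fp$ be such a kernel, with fraction field $L$. Each $D_i$ induces a derivation from the subfield generated by $z_{T-1}$ to $L$. Extend it to $L$. We obtain rational vector fields on the variety of $\fp$ that project to the $\xi_i$. By the Artin--Lang theorem, this variety has a smooth real point at which they are all regular. A small neighbourhood of that point in the real locus is an invariant manifold.

Conversely, let $W\subseteq V$ be invariant. Shrink $W$ so that its ideal $\fp$ in $\Q[z_T]$ is maximal among the ideals of its nonempty open subsets. Then $\fp$ is prime and real, and it contains $\Sigma$. If $f\in\fp\cap\Q[z_{T-1}]$, then $D_if=df(\xi_i)$ vanishes on $W$.
\end{proof}

\begin{theorem}\label{space}
Let $\sigma$ bound $N$, $m$, the degree of $P$, and the length of the data. Whether $V$ contains an invariant manifold can be decided in space $\sigma^{O(1)}$.
\end{theorem}

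The natural procedure repeatedly discards the points at which tangency fails, and it stops because the dimension drops; compare \citep[\S3]{GKO}. Carried out with radicals and projections, it raises the degrees to a power at each step. We instead read the tangent spaces from the gradient on an infinitesimal level set, which only multiplies the degree by a constant. Such deformations are standard in real algebraic geometry \citep{BPR}, and \citet{Gabrielov} used Milnor fibres in a similar spirit to bound multiplicities along trajectories.

\subsection{A descending sequence of sets}

Put $M=(N+1)^2$. Adjoin to $\RR$ infinitesimals
$$
1\gg\eta_M\gg\dots\gg\eta_1\gg\ve_1\gg\dots\gg\ve_M>0,
$$
each smaller than every positive element of the field generated over $\RR$ by those on its left. Let ${\bf R}$ be the real closure of the resulting field. Let ${\bf R}_k\subseteq{\bf R}$ be the real closure of $\RR(\eta_1,\dots,\eta_k,\ve_1,\dots,\ve_k)$. For a semialgebraic set $X$ over ${\bf R}$, let $\st X$ be the set of real points infinitely close to a point of $X$. It is closed, and it is semialgebraic by quantifier elimination.

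Fix real parameters $c=(\varrho,C_1,\dots,C_M)$, where $\varrho\in\RR$ and the $C_k$ are $N\times N$ matrices. For $p\in\RR^N$ put
$$
Q_k(z,p)=|C_kp|^2+\sum_i(p\cdot\xi_i(z))^2.
$$
Define polynomials $f_k(z,t_0,\dots,t_k)$ over ${\bf R}_k$ by $f_0=P(z)^2+(|z|^2+t_0^2-\varrho)^2$ and
\begin{equation}\label{recursion}
f_k=(f_{k-1}-\ve_k)^2+\sum_{l<k}\Big(\frac{\dd f_{k-1}}{\dd t_l}\Big)^2
+\Big(Q_k(z,\grad f_{k-1})+t_k^2-\eta_k|\grad f_{k-1}|^2\Big)^2,
\end{equation}
where $\grad$ is the gradient with respect to $z$. By induction, the sublevel sets of $f_k$ are closed and bounded over ${\bf R}$. Put
$$
A_k=\st\{z:f_k(z,t)=0\text{ for some }t\},
$$
so that $A_0=V\cap\{|z|^2\leq\varrho\}$.

The critical values of $f_{k-1}$ lie in ${\bf R}_{k-1}$, so $\ve_k$ is not one of them. Hence $\grad f_{k-1}\neq0$ wherever
\begin{equation}\label{polar}
f_{k-1}(z,t)=\ve_k\qquad\text{and}\qquad \dd f_{k-1}/\dd t_l=0\quad(l<k).
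\end{equation}
Let $\tilde\Lambda_k$ be the set of pairs $(z,p)$ such that $p$ is a unit vector parallel to $\grad f_{k-1}(z,t)$ for some solution $(z,t)$ of \eqref{polar}. This set is closed and bounded. Put $\Lambda_k=\st\tilde\Lambda_k$.

Part (2) of the next lemma is a form of the known fact that limits of conormal varieties are isotropic; see \citep[Chapter 8]{KS}.

\begin{lemma}\label{conormal}
Let $1\leq k\leq M$.
\begin{enumerate}
\item $A_k=\{z:Q_k(z,p)=0\text{ for some }p\text{ with }(z,p)\in\Lambda_k\}$, and $A_k\subseteq A_{k-1}$.
\item Let $S$ be a manifold. For all $z\in S$ outside a semialgebraic subset of smaller dimension, every $p$ with $(z,p)\in\Lambda_k$ is orthogonal to $T_zS$.
\item Let $S$ be a manifold that is open in $A_{k-1}$. If $z\in S$ and $p$ is a unit vector orthogonal to $T_zS$, then $(z,p)\in\Lambda_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For every real $\rho>0$, the polynomial $f_{k-1}$ has a positive lower bound in ${\bf R}_{k-1}$ on the set of points at distance at least $\rho$ from its zero set. So every point of $Y=\{f_{k-1}\leq\ve_k\}$ is infinitely close to that zero set. By induction the $z$-coordinates of the points of $Y$ are finite, and their standard parts form $A_{k-1}$. In particular $A_k\subseteq A_{k-1}$.

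(1) By \eqref{recursion}, $A_k$ consists of the standard parts of those $\tilde z$ for which there is $(\tilde z,\tilde p)\in\tilde\Lambda_k$ with $Q_k(\tilde z,\tilde p)\leq\eta_k$. This gives one inclusion. For the other, let $(z,p)\in\Lambda_k$ satisfy $Q_k(z,p)=0$. The set $\tilde\Lambda_k$ is defined over the real closure ${\bf R}'$ of ${\bf R}_{k-1}(\ve_k)$, so it has a point nearest to $(z,p)$ with coordinates in ${\bf R}'$. The value of $Q_k$ there is an infinitesimal of ${\bf R}'$, and every such infinitesimal is less than $\eta_k$.

(2) Suppose not. By semialgebraic choice there is a semialgebraic arc $(z(\tau),p(\tau))$ in $\Lambda_k$, with $z(\tau)$ of class $C^1$, such that $p(\tau)\cdot z'(\tau)\neq0$ throughout. Extend it to ${\bf R}$. Choose semialgebraically a nearest point $(\tilde z(\tau),\tilde p(\tau))$ of $\tilde\Lambda_k$, together with a witness $t(\tau)$ for \eqref{polar}. On some interval with real endpoints, $\tilde z$ and $t$ are of class $C^1$ and each coordinate of $\tilde z'-z'$ is monotone.

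At real $\tau$ the differences $\tilde z-z$ and $\tilde p-p$ are infinitesimal. The mean value theorem, applied on each side of a real interior point, and monotonicity show that $\tilde z'-z'$ is infinitesimal there as well. Differentiating $f_{k-1}(\tilde z,t)=\ve_k$ gives $\tilde p\cdot\tilde z'=0$. Taking standard parts gives $p\cdot z'=0$, a contradiction.

(3) For a small real $\rho>0$, the point $z$ is the unique point of $A_{k-1}$ nearest to $z+\rho p$. Choose $(\tilde z,t)\in Y$ minimizing the distance from $\tilde z$ to $z+\rho p$. Then $\tilde z$ is infinitely close to $z$. The minimum is not attained in the interior of $Y$, so by the Lagrange condition \eqref{polar} holds and $\grad f_{k-1}$ is parallel to $z+\rho p-\tilde z$. This vector is infinitely close to $\rho p$.
\end{proof}

Call a semialgebraic set \emph{good} if some relatively open subset of it is an invariant manifold.

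\begin{proposition}\label{descent}
The set $V$ contains an invariant manifold if and only if $A_k$ is good for some parameters $c$ and some $k\leq M$.
\end{proposition}
\begin{proof}
Since $A_k\subseteq V$, the condition is sufficient. Suppose that $V$ contains an invariant manifold, and choose $\varrho$ so that $A_0$ contains one.

Order pairs of integers lexicographically. The \emph{type} of a nonempty semialgebraic set is the largest pair $(\dim S,\dim\pi S)$ over the manifolds $S$ contained in it. If $A$ contains an invariant manifold, let $\mu(A)$ be the least type of $A\cap O$, where $O$ ranges over the open semialgebraic sets such that $A\cap O$ contains an invariant manifold. There are at most $M$ types. It therefore suffices to prove the following claim, and to choose $C_1,C_2,\dots$ successively.

\medskip
\noindent{\bf Claim.} If $A_{k-1}$ contains an invariant manifold and is not good, then $C_k$ can be chosen so that $A_k$ contains an invariant manifold and $\mu(A_k)<\mu(A_{k-1})$.

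\smallskip
\noindent{\it Proof of Claim.} Note that $A_{k-1}$ and $\Lambda_k$ do not depend on $C_k$. Let $A_{k-1}\cap O$ have type $(e,d)=\mu(A_{k-1})$ and contain the invariant manifold $W$. Stratify it into finitely many connected Nash manifolds that satisfy the frontier condition and on which $\pi$ has constant rank. Its type is the largest type of a stratum, and the strata of dimension $e$ are open in $A_{k-1}$.

Shrink $W$ so that it lies in one stratum $S_0$. A small ball around a point of $W$ meets only strata whose closure contains $S_0$. By the minimality of $(e,d)$, one of these strata, say $S_1$, has type $(e,d)$. Thus $W\subseteq\overline{S_1}$.

Since $A_{k-1}$ is not good, each stratum $S$ of type $(e,d)$ has a point $z$ and an index $i$ for which
\begin{equation}\label{span}
\pi(T_zS)+\RR\,\xi_i(z)
\end{equation}
has dimension $d+1$. Choose a subspace $\mathcal P\subseteq H$ of dimension $d+1$ in which no nonzero vector is orthogonal to any one of these finitely many spaces. As $S$ is connected and analytic, the same holds for the space \eqref{span} at all $z\in S$ outside a subset of smaller dimension. Let $C_k$ have kernel $\mathcal P$.

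A vector in $H$ is orthogonal to $T_zS$ exactly when it is orthogonal to $\pi(T_zS)$. Parts (1) and (2) of Lemma~\ref{conormal} now show that $\dim(A_k\cap S)<e$ for every stratum $S$ of type $(e,d)$. So the type of $A_k\cap O$, if this set is nonempty, is less than $(e,d)$.

For each $z\in S_1$, the space $\mathcal P$ contains a unit vector $p$ orthogonal to the $d$-dimensional space $\pi(T_zS_1)$. By Lemma~\ref{conormal}(3), $(z,p)\in\Lambda_k$. Since $\Lambda_k$ is closed, for every $w\in W$ there is $p\in\mathcal P$ with $(w,p)\in\Lambda_k$. By Lemma~\ref{conormal}(2), for all $w$ in a nonempty open semialgebraic subset of $W$ this $p$ is orthogonal to $\pi(T_wW)$, and hence to every $\xi_i(w)$. That subset is an invariant manifold contained in $A_k\cap O$. This proves the claim.
\end{proof}

\subsection{The space bound}

\begin{proof}[Proof of Theorem~\ref{space}]
Regard $f_k$ as an integer polynomial in $z,t,c,\eta,\ve$. It has $\sigma^{O(1)}$ variables, and $\deg f_k\leq4\deg f_{k-1}+O(1)$. Its degree and the bit length of its coefficients are therefore $2^{\sigma^{O(1)}}$.

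A real point $z$ lies in $A_k$ if and only if, for every real $\rho>0$, the formula
$$
\Psi(z,\rho,c,\eta,\ve):\qquad\exists\tilde z\,\exists t\ \big(f_k(\tilde z,t)=0\ \wedge\ |\tilde z-z|^2<\rho\big)
$$
holds in ${\bf R}$. By Fact~\ref{renegar}(1), $\Psi$ is equivalent to a quantifier-free formula whose polynomials have degree less than an explicit integer $E=2^{\sigma^{O(1)}}$. A real polynomial of degree less than $E$ has the same sign at $(\eta_M,\dots,\eta_1,\ve_1,\dots,\ve_M)$ as at
$$
\gamma(\tau)=\big(\tau,\tau^E,\tau^{E^2},\dots,\tau^{E^{2M-1}}\big)
$$
for all small real $\tau>0$, because the same monomial dominates in both cases. Hence, over $\RR$,
\begin{equation}\label{member}
z\in A_k\iff\forall\rho>0\ \forall\tau_0>0\ \exists\tau\in(0,\tau_0)\ \ \Psi(z,\rho,c,\gamma(\tau)).
\end{equation}

Every nonempty semialgebraic set has a relatively open subset that is a manifold, and there the tangent cone is the tangent space. So $A$ is good if and only if, at all points $z$ of $A$ near some $a\in A$, each $\xi_i(z)$ is the projection of a vector in the tangent cone of $A$. Explicitly:
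\begin{multline*}
\exists a\in A\ \exists\rho>0\ \forall z\in A\text{ with }|z-a|<\rho\ \ \exists v_1,\dots,v_m\ \forall\beta>0\\
\exists w_1,\dots,w_m\in A\ \exists\tau_1,\dots,\tau_m\in(0,\beta)\quad
\bigwedge_i\big(\pi v_i=\xi_i(z)\ \wedge\ |w_i-z-\tau_iv_i|<\beta\tau_i\big).
\end{multline*}
Insert \eqref{member}, merge the quantifier blocks of the $m$ conditions $w_i\in A_k$, and quantify $c$ existentially. For each $k\leq M$ we obtain a sentence with a bounded number of blocks, with $\sigma^{O(1)}$ variables and sign conditions, and with degrees and bit lengths $2^{\sigma^{O(1)}}$. By Proposition~\ref{descent}, it suffices to decide these sentences. Fact~\ref{renegar}(2) does so in work space $\sigma^{O(1)}$.

The sentences are too long to store, but any requested bit can be recomputed. In the dense representation, a step of \eqref{recursion} takes space logarithmic in the length of its input and output, that is, space $\sigma^{O(1)}$. Composing at most $M$ such steps multiplies the space by $O(M)$.
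\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
By Lemma~\ref{normal} we may assume that $\KK=\RR$ and that $\Sigma$ has order at most one. Put $T=(10n)^{m^m}$. If $\Sigma$ is consistent over $\RR$, the relations of order at most $T$ of a solution form a real kernel containing $\Sigma$. The converse holds by Theorem~\ref{realize}. By Lemma~\ref{geometric} and Theorem~\ref{space}, the existence of such a kernel can be decided in space polynomial in $s+\nu(T)=s^{O(m^{m+1})}$. Since $m\leq s$, this is at most $2^{2^{O(s\log s)}}$.
\end{proof}

\section{Some applications}\label{applications}

\subsection{Differential elimination and radical membership}

The following lower bounds require no complexity-theoretic hypothesis.

\begin{corollary}\label{time}
There is a constant $c>0$ such that no algorithm, deterministic or nondeterministic, recognizes the systems consistent over $\KK$ in time $O(2^{2^{s^c}})$, or in time $O(s^{2^{cm}})$.
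\end{corollary}
\begin{proof}
By the nondeterministic time hierarchy theorem \citep{SFM}, some language is recognized in nondeterministic time $2^{2^{2\ell}}$ but not in nondeterministic time $O(2^{2^\ell})$, where $\ell$ is the input length. Cook's theorem and Theorem~\ref{simulate}, with $k=2\ell+O(1)$, reduce it to the consistency of systems with $m=O(\ell)$ and $s=\ell^{O(1)}$. For small $c$, both displayed bounds are $O(2^{2^\ell})$ on these systems.
\end{proof}

The Rosenfeld--Gr\"obner algorithm \citep{BLOP} and the differential Thomas decomposition \citep{BGLR} return an empty decomposition exactly when the input is inconsistent. Corollary~\ref{time} applies to them, and to every other method that decides consistency, however it represents its output. The nondeterministic statement also rules out short, efficiently checkable certificates of consistency.

A differential polynomial $g$ lies in the radical differential ideal generated by $\Sigma$ over $\Q(x)$ if and only if $\Sigma$ together with $vg=1$ is inconsistent, where $v$ is a new unknown. Taking $g=1$ for the lower bound, we obtain:

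\begin{corollary}
Membership in radical differential ideals is hard for $\mathsf{co}\text{-}\mathsf{2NEXPTIME}$ and belongs to $\mathsf{2EXPSPACE}$.
\end{corollary}

\subsection{A fixed number of derivations}

The doubly exponential cost comes entirely from the number of derivations.

\begin{corollary}
For each fixed $m$, consistency over $\KK$ is $\mathsf{NP}$-hard and belongs to $\mathsf{PSPACE}$. If exponents and orders are written in binary, it belongs to $\mathsf{EXPSPACE}$, and it is $\mathsf{NEXPTIME}$-hard for $m\geq4$.
\end{corollary}
\begin{proof}
The upper bounds follow from Theorem~\ref{main}(2), after conversion to unary in the second case. Systems of order zero give $\mathsf{NP}$-hardness. For the last assertion, repeat the proof of Theorem~\ref{simulate} with $h$, $M$ and $N$ singly exponential. The required powers of operators can then be written directly, so only the four main variables are needed.
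\end{proof}

\subsection{Smooth solutions of real systems}\label{smooth}

By Ritt's theorem of zeros, consistency over $\CC$ is equivalent to the existence of a holomorphic solution on some open set \citep{Ritt,PPR}. We recall why the real analogue holds.

Ritt's proof \citep[Chapters VIII and IX]{Ritt} starts from the prime differential ideal of an abstract solution. It takes a point, outside a proper subvariety, of the variety defined by a finite-order part of that ideal, and uses it as initial data in Riquier's existence theorem. If the abstract solution lies in a formally real field, the Artin--Lang theorem lets us choose a real point. With real initial data all Taylor coefficients are real, and we obtain a real analytic solution. Conversely, the Taylor series of a smooth solution at any point is a solution in a ring of real formal power series, whose fraction field is formally real.

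\begin{corollary}
Deciding whether a system has a real $C^\infty$ solution on some nonempty open subset of $\RR^m$ is in $\mathsf{2EXPSPACE}$, and in $\mathsf{PSPACE}$ for fixed $m$. It is $\mathsf{2NEXPTIME}$-hard already for one equation of degree four in one unknown, with integer coefficients.
\end{corollary}
\begin{proof}
By the preceding discussion, this problem is consistency over $\RR$. For the lower bound, take the sum of the squares of the equations in Theorem~\ref{main}(1).
\end{proof}

\end{document}
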